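\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}^M}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cl}[1]{\overline{\{#1\}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nis}{\mathrm{Nis}}

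\title[A Bass--Milnor--Serre theorem in higher dimension]{The Bass--Milnor--Serre theorem and the uniqueness of reciprocity laws in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the top cohomology of the relative Milnor K-sheaves of an arithmetic scheme in every weight larger than the dimension. This extends to arbitrary dimension the theorem of Bass, Milnor and Serre on relative $SK_1$, including their formula for its order, and Moore's uniqueness theorem for reciprocity laws.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an integral scheme of dimension $d\geq 1$ which is separated and of finite type over $\Z$. Let $K$ be its function field, $\mu(K)$ the finite group of roots of unity in $K$ and $m$ the order of $\mu(K)$. For a non-zero coherent ideal $I\subset\cO_X$ we put
$$\cK_n(I):=\ker[\cK_n(\cO_X)\to\cK_n(\cO_X/I)]\quad\text{and}\quad SK_1(X,I):=H^d(X,\cK_{d+1}(I)).$$

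If $X$ is the spectrum of the ring of integers of a number field, then $SK_1(X,I)$ is the relative $SK_1$ computed by Bass, Milnor and Serre in their solution of the congruence subgroup problem \cite{BMS67}. It vanishes if $K$ has a real place. Otherwise it is cyclic of an order $r\mid m$ which is given by
\begin{equation}\label{bms}
\ord_p(r)=\min_{v\mid p}\Big[\frac{v(I)}{v(p)}-\frac{1}{p-1}\Big]_{[0,\ord_p(m)]}.
\end{equation}
Here $[t]_{[0,a]}$ is the integer in $[0,a]$ nearest to $\lfloor t\rfloor$. The passage to the limit over $I$ corresponds to Moore's theorem \cite{Mo68} that the product formula for Hilbert symbols is the only reciprocity law for continuous symbols on a global field.

In higher dimension the top cohomology of $\cK_n(I)$ is understood for $n=d$: taken in the Nisnevich topology, it is the idele class group by which Kato and Saito describe the abelian extensions of $K$ (see \cite{KS86} and \cite{Ke11}). In this article we solve the corresponding problem for all $n>d$. As far as we know, the idea that weight $d+1$ should carry a generalization of the theorems of Bass--Milnor--Serre and Moore goes back to Kato \cite{Ka86a}. For $I=\cO_X$ and $X$ smooth and projective over a finite field, the groups in question are higher Chow groups of zero-cycles and were determined by Akhtar \cite{Ak04}. For further results on higher zero-cycles without modulus, over arithmetic rings and fields, see \cite[Sec. 8]{HL21}, \cite{GKR26} and \cite{HS26}. For $d\geq 2$ and general $X$ and $I$ we know of no computation of $SK_1(X,I)$, nor of a proof that it is finite.

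For every maximal chain $P=(p_0,\dots,p_d)$ of points of $X$ there is a higher Hilbert symbol $(-)_P:K^M_{d+1}(K)\to\mu(K)$ (see Definition \ref{defsymbol}). Let $\mu(X,I)\subset\mu(K)$ be the subgroup generated by all $(\alpha)_P$ with $\alpha$ in the image of the stalk of $\cK_{d+1}(I)$ at the codimension one point $p_{d-1}$. Our main result is as follows.

\begin{theorem}\label{main}
\begin{enumerate}
\item $H^d(X,\cK_n(I))=0$ for $n\geq d+2$.
\item $SK_1(X,I)$ is cyclic of order dividing $m$. It vanishes if $X$ is not proper over $\Z$ or if $K$ is formally real.
\item Let $X$ be proper and $K$ not formally real. Then the Hilbert symbols induce an isomorphism
$$SK_1(X,I)\xrightarrow{\ \cong\ }\mu(K)/\mu(X,I).$$
The group $\mu(X,I)$ is trivial if $I\subset m^2\cO_X$, and hence always if $\mathrm{ch}(K)>0$. In particular $\varprojlim_I SK_1(X,I)\cong\mu(K)$.
\item Let in addition $X$ be normal. Then $SK_1(X,I)\cong\mu_r$, where $r$ is the largest divisor of $m$ such that
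$$I\subset p^{\ord_p(r)}(\zeta_p-1)\cO_X\quad\text{for all primes }p\mid r.$$
Here $\zeta_p\in\mu(K)$ is an element of order $p$.
\end{enumerate}
\end{theorem}

In characteristic zero, (4) says that formula (\ref{bms}) holds in every dimension, with $v$ running through the codimension one points of $X$ above $p$. Parts (1)--(3) allow arbitrary singularities. For non-normal $X$ we obtain the local description (3) but no closed formula for the order.

The proof has two halves. An idelic argument of Kato and Saito shows that $SK_1(X,I)$ is generated by the groups $k(x)^\times$ for the closed points $x$ of any small dense open subset. We observe that Moore's theorem, applied to the curves on $X$, forces all these groups to have the same image. This gives the upper bound. The lower bound and the exact order are read off from the residue maps in Kato's complex \cite{Ka86b}.

In the final section we show that for normal $X$ the Nisnevich topology gives the same groups, and we deduce the following extension of Moore's theorem. Conditions (C) and (R), stated in Lemma \ref{dual}, are continuity and the Kato--Parshin reciprocity laws.

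\begin{corollary}\label{unique}
Let $X$ be proper and $A$ an abelian group. Let $(c_P:K^M_{d+1}(K)\to A)_P$ be a family of homomorphisms, indexed by the maximal chains on $X$, which satisfies {\rm (R)} and which satisfies {\rm (C)} for the sheaf $\cK_{d+1}(I)$ for some $I\neq0$. If $K$ is formally real, then all $c_P$ are zero. Otherwise there is a unique homomorphism $\phi:\mu(K)\to A$ such that $c_P=\phi\circ(-)_P$ for all $P$.
\end{corollary}

\begin{notation}
We write $\eta$ for the generic point of $X$ and $X_i$ for the set of points whose closure has dimension $i$. Such points have codimension $d-i$. We write $y\succ x$ if $x$ has codimension one in $\cl y$. Sheaves on $X$ are Zariski sheaves except in Section \ref{secrel}, and the cohomology of a field is Galois cohomology.

For a ring $R$ we define $K^M_n(R)$ as the quotient of $(R^\times)^{\otimes n}$ by the tensors in which two entries add up to $1$, and $\cK_n$ is the associated sheaf. Since units and Steinberg relations lift along surjections of local rings, a stalk $\cK_n(I)_x$ is generated by the symbols of units having one entry in $1+I_x$.
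\end{notation}

\section{Chains and local cohomology}

\begin{definition}
\begin{enumerate}
\item A maximal chain on $X$ is a sequence $P=(p_0,\dots,p_d)$ with $p_i\in X_i$ and $p_{i+1}\succ p_i$. For $0\leq i\leq d-1$ we denote by $B_i(P)$ the set of maximal chains which differ from $P$ at most in the entry $p_i$.
\item For $y\succ x$ we denote by $\Sigma(y,x)$ the finite set of discrete valuations of $k(y)$ given by the normalization of $\cO_{\cl y,x}$.
\end{enumerate}
\end{definition}

As $X$ is separated, the sets $\Sigma(y,x)$ for fixed $y$ are pairwise disjoint.

Let $\cF$ be a sheaf of abelian groups on $X$. For a point $x$ of codimension $c$ put $C_x:=H^c_x(\Spec\cO_{X,x},\cF)$. The coniveau spectral sequence (see \cite[Ch. IV]{Ha66}) provides maps $\partial_{yx}:C_y\to C_x$ for $y\succ x$ which form a complex
$$\cF_\eta=C_\eta\to\bigoplus_{x\in X_{d-1}}C_x\to\dots\to\bigoplus_{x\in X_0}C_x.$$
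By Grothendieck's vanishing theorem this is the top row of the spectral sequence. Hence
\begin{equation}\label{global}
H^d(X,\cF)=\coker\Big[\bigoplus_{y\in X_1}C_y\to\bigoplus_{x\in X_0}C_x\Big].
\end{equation}
Applying this to the punctured spectrum of $\cO_{X,x}$ gives
\begin{equation}\label{local}
C_x=\begin{cases}\coker[\cF_x\to\cF_\eta]&\text{if }c=1,\\[2pt]
\coker\big[\bigoplus_zC_z\to\bigoplus_{y\succ x}C_y\big]&\text{if }c\geq2,\end{cases}
\end{equation}
where $z$ runs through the generizations of $x$ of codimension $c-2$. In particular every $C_x$ is generated by iterated boundaries of elements of $\cF_\eta$. For a maximal chain $P$ we denote by
$$\partial_P:\cF_\eta\to C_{p_0}\to H^d(X,\cF)$$
the map induced by $\partial_{p_1p_0}\circ\dots\circ\partial_{p_dp_{d-1}}$. The images of the $\partial_P$ generate $H^d(X,\cF)$.

\begin{lemma}[cf. {\cite[Sec. 1.6]{KS86}}]\label{dual}
Let $A$ be an abelian group. The assignment $\phi\mapsto(\phi\circ\partial_P)_P$ identifies $\mathrm{Hom}(H^d(X,\cF),A)$ with the set of families of homomorphisms $(c_P:\cF_\eta\to A)_P$ such that for every $P$:
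\begin{itemize}
\item[(C)] $c_P$ vanishes on the image of $\cF_{p_{d-1}}$.
\item[(R)] For $\alpha\in\cF_\eta$ and $0\leq i\leq d-1$, the sum $\sum_{P'\in B_i(P)}c_{P'}(\alpha)$ is finite and equal to zero.
\end{itemize}
\end{lemma}

\begin{proof}
By the above, the assignment is injective and its values satisfy (C) and (R). Let conversely $(c_P)$ be given. By descending induction on $i$ we construct for every initial segment $(p_0,\dots,p_i)$ a map $c_{(p_0,\dots,p_i)}:C_{p_i}\to A$ whose composite with $\partial_{p_{i+1}p_i}\circ\dots\circ\partial_{p_dp_{d-1}}$ is $c_P$, for every maximal chain $P$ extending the segment.

For $i=d-1$ this is possible by (C) and (\ref{local}). Let $i\leq d-2$. The map $\sum_yc_{(p_0,\dots,p_i,y)}$ on $\bigoplus_{y\succ p_i}C_y$ kills the image of each $C_z$ in (\ref{local}). Indeed, it suffices to check this on iterated boundaries, where it is condition (R) for the index $i+1$. So this map factors through $C_{p_i}$. In the same way (R) for the index $0$ shows that $\sum_{x\in X_0}c_{(x)}$ factors through the cokernel (\ref{global}).
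\end{proof}

From now on $n>d$ and $\cF=\cK_n(I)$. We call a dense open subset $U\subset X$ \emph{good} if $I|_U=\cO_U$ and $U$ is smooth over $\Z$ or over a finite field. Good open subsets exist by generic smoothness. On them we have the following purity theorem of Kato, which does not rely on the Gersten conjecture.

\begin{theorem}[{\cite[Thms. 1 and 2]{Ka86a}}, see also {\cite[Sec. 2]{KS86}}]\label{purity}
Let $U$ be good. For $x\in U$ of codimension $c$ there are isomorphisms $C_x\cong K^M_{n-c}(k(x))$. Under them $\partial_{yx}$ is, up to sign, the sum over $v\in\Sigma(y,x)$ of the tame symbol at $v$ followed by the norm from $k(v)$ to $k(x)$.
\end{theorem}

\section{Continuity and approximation}

In this section we show that $H^d(X,\cF)$ is generated by the closed points of any good open subset.

\begin{definition}
Let $F$ be a field, $\Sigma$ a finite set of inequivalent discrete valuations of $F$ and $q,N\geq1$. We denote by $K^M_q(F,\Sigma,N)\subset K^M_q(F)$ the subgroup generated by the symbols $\{a,b_2,\dots,b_q\}$ with $b_i\in F^\times$ arbitrary and $v(a-1)\geq N$ for all $v\in\Sigma$.
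\end{definition}

\begin{lemma}\label{approx}
Let $\Sigma$ and $\Sigma'$ be disjoint and $\gamma\in K^M_q(F)$. Then there is an element $\gamma'\in K^M_q(F,\Sigma',N)$ with $\gamma'-\gamma\in K^M_q(F,\Sigma,N)$.
\end{lemma}

\begin{proof}
We may assume that $\gamma=\{a,b_2,\dots,b_q\}$. Using weak approximation, replace $a$ by an element which is close to $a$ at $\Sigma$ and close to $1$ at $\Sigma'$.
\end{proof}

We will twice use the following identity of Dennis--Stein type (cf. \cite{DS75}). For $e,b\in F\setminus\{0,1\}$ with $eb\neq1$,
\begin{equation}\label{ds}
\{1-eb,\,b\}=\Big\{\frac{1-eb}{1-e},\,\frac{b-1}{1-e}\Big\}\quad\text{in }K^M_2(F).
\end{equation}
To check it, put $s=(1-eb)/(1-e)$. Then $1-s=e(b-1)/(1-e)$, so the right hand side equals $-\{s,e\}=-\{1-eb,e\}=\{1-eb,b\}$.

\begin{lemma}[cf. {\cite[Prop. 2]{Ka83}}]\label{units}
Let $(R,\fm)$ be an excellent local domain of dimension one with fraction field $F$ and normalization $\tilde R$. Let $\Sigma$ be the set of valuations given by $\tilde R$ and let $0\neq J\subset\fm$ be an ideal. For large $N$ the group $K^M_q(F,\Sigma,N)$ is contained in the subgroup generated by the symbols $\{a,u_2,\dots,u_q\}$ with $a\in1+J$ and $u_i\in R^\times$.
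\end{lemma}

\begin{proof}
Choose $f\neq0$ with $f\tilde R\subset J$ and put $c=1+\max_{v\in\Sigma}v(f)$. Let $B$ be the set of $b\in f\tilde R$ with $v(b)\leq c$ for all $v\in\Sigma$. It generates $F^\times$, because it contains $fu$ whenever $u$ is a unit or a prime element of the principal ideal domain $\tilde R$.

Let $N\geq qc$ and consider $\{a,b_2,\dots,b_q\}$ with $b_i\in B$, $a\neq1$ and $v(a-1)\geq N$ for all $v\in\Sigma$. If $q\geq2$, write $a=1-eb_2$. Then $v(e)\geq N-c\geq c$, so $e\in J$. By (\ref{ds}) we have $\{a,b_2\}=\{a',u_2\}$ with $u_2\in R^\times$ and $v(a'-1)\geq N-c$. Treat $b_3,\dots,b_q$ in the same way. At the end the first entry is congruent to $1$ to order at least $N-(q-1)c\geq c$ at all $v\in\Sigma$, and so lies in $1+J$.
\end{proof}

\begin{lemma}\label{cont}
Let $U$ be good, let $y\in U$ be of codimension $t$ and let $x\in X$ with $y\succ x$. Then $\partial_{yx}:K^M_{n-t}(k(y))\to C_x$ vanishes on $K^M_{n-t}(k(y),\Sigma(y,x),N)$ for large $N$.
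\end{lemma}

\begin{proof}
We use induction on $t$. For $t=0$ the claim follows from (\ref{local}) and Lemma \ref{units} with $R=\cO_{X,x}$ and $J=I_x\cap\fm_x$.

Let $t\geq1$. As $\cO_{X,y}$ is regular, there is a point $z\succ y$ such that $\cl z$ is regular at $y$. Put $R=\cO_{\cl z,x}$. The height one primes of $R$ correspond to the points $y'$ with $z\succ y'\succ x$. Let $\mathfrak q$ be the prime corresponding to $y$ and let $\pi\in R$ generate $\mathfrak qR_{\mathfrak q}$. Let $S$ be the finite set of those $y'\neq y$ which lie outside $U$ or at which $\pi$ vanishes. By induction there is an $N'$ such that $\partial_{zy'}$ vanishes on $K^M_{n-t+1}(k(z),\Sigma(z,y'),N')$ for all $y'\in S$. Choose $g\in\fm_R\setminus\mathfrak q$ in the $N'$-th power of every prime in $S$.

By Lemma \ref{units} for $R/\mathfrak q$ it suffices to show that $\partial_{yx}$ kills the reduction $\alpha$ of any symbol $\{a,u_2,\dots,u_{n-t}\}$ with $a\in1+gR$ and $u_i\in R^\times$. Put
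$$\beta=\{\pi,a,u_2,\dots,u_{n-t}\}\in K^M_{n-t+1}(k(z))=C_z.$$
By Theorem \ref{purity} we have $\partial_{zy}\beta=\pm\alpha$. For $y'\in S$ we have $\partial_{zy'}\beta=0$ by the choice of $g$. Every other $y'$ lies in $U$ and all entries of $\beta$ are units there, so again $\partial_{zy'}\beta=0$. The relation $\sum_{y'}\partial_{y'x}\partial_{zy'}\beta=0$ now gives $\partial_{yx}\alpha=0$.
\end{proof}

\begin{proposition}\label{gen}
For every good $U$ the map
$$\bigoplus_{x\in U\cap X_0}K^M_{n-d}(k(x))\to H^d(X,\cK_n(I))$$
is surjective.
\end{proposition}

\begin{proof}
Let $z\in U$, $y\notin U$, $z\succ y$ and $\gamma\in C_z$. There are only finitely many $y'\notin U$ with $z\succ y'$. By Lemmas \ref{approx} and \ref{cont} we therefore find $\gamma'\in C_z$ such that
\begin{equation}\label{move}
\partial_{zy}\gamma'=\partial_{zy}\gamma\quad\text{and}\quad\partial_{zy'}\gamma'=0\ \text{ for all }y'\notin U,\ y'\neq y.
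\end{equation}

We claim that for every $x\neq\eta$ the group $C_x$ is generated by the $\partial_{yx}C_y$ with $y\in U$. This is clear if $x$ has codimension one. In general we use induction on the codimension. By (\ref{local}) and the induction hypothesis we only have to consider elements $\partial_{yx}\partial_{zy}\gamma$ with $z,y,\gamma$ as above. For these, (\ref{move}) gives
$$\partial_{yx}\partial_{zy}\gamma=-\sum_{y'\in U,\ z\succ y'\succ x}\partial_{y'x}\partial_{zy'}\gamma',$$
which proves the claim.

Finally let $y\notin U$ be a closed point. By the claim, $C_y$ is generated by elements $\partial_{zy}\gamma$ with $z\in U$. By (\ref{global}) and (\ref{move}) such an element has the same class in $H^d(X,\cF)$ as $-\sum_{y'\in U}\partial_{zy'}\gamma'$.
\end{proof}

\begin{remark}
The arguments for Lemma \ref{cont} and Proposition \ref{gen} are due to Kato and Saito, who work in the Nisnevich topology (\cite[Prop. 2.7, Thm. 2.5]{KS86}, see also \cite[Sec. 6]{Ke11}). L\"uders carried them out in the Zariski topology, for $I$ the ideal of a divisor and assuming the Gersten conjecture \cite[Lem. 4.5, Prop. 5.1]{Lu19}. We have included the proofs because we need arbitrary $X$ and $I$.
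\end{remark}

\section{Hilbert symbols}

We first recall Moore's theorems. For a non-complex place $w$ of a global field $L$ let $(-)_w:K_2^M(L)\to\mu(L_w)$ be the Hilbert symbol.

\begin{theorem}[{\cite{Mo68}, see also \cite[Appendix]{Mi71} and \cite{CW72}}]\label{moore}
\begin{enumerate}
\item Let $F$ be a non-archimedean local field and $A$ an abelian group. Every locally constant bimultiplicative map $c:F^\times\times F^\times\to A$ with $c(a,1-a)=0$ for all $a\neq0,1$ is the composite of the Hilbert symbol and a homomorphism $\mu(F)\to A$.
\item For a global field $L$ the sequence
$$K^M_2(L)\to\bigoplus_{w\text{ non-complex}}\mu(L_w)\to\mu(L)\to0$$
is exact. The second map is given on $\mu(L_w)$ by the surjection $\zeta\mapsto\zeta^{[\mu(L_w):\mu(L)]}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{semilocal}
Let $\Sigma$ be a finite set of finite places of a global field $L$ and let $\psi:K^M_2(L)\to A$ be a homomorphism vanishing on $K^M_2(L,\Sigma,N)$. Then $\psi=\sum_{w\in\Sigma}\psi_w\circ(-)_w$ for suitable homomorphisms $\psi_w:\mu(L_w)\to A$.
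\end{lemma}

\begin{proof}
Put $G_w=L_w^\times/(1+\fm_w^N)$. By weak approximation, $(a,b)\mapsto\psi\{a,b\}$ induces a skew-symmetric pairing on $\prod_{w\in\Sigma}G_w$. Fix $w$ and write this product as $G_w\times G'$.

Let $a\in L_w^\times$ and $b=(b_{w'})_{w'\neq w}$, with $b_{w'}\in L_{w'}^\times$, have valuations at least $N$. Choose $s\in L$ close to $a$ at $w$ and close to $1-b_{w'}$ at each $w'\neq w$. Then $s$ and $1-s$ map to $(a,1)$ and $(1,b)$, so these two elements pair to zero. Since such $a$ generate $G_w$ and such $b$ generate $G'$, the subgroups $G_w$ and $G'$ are orthogonal.

Now let $a\in L_w\setminus\{0,1\}$ be arbitrary. Choose $s\in L$ close to $a$ at $w$ and close to $0$ at each $w'\neq w$. Then $1-s$ maps to $(1-a,1)$, and orthogonality shows that $a$ and $1-a$ pair to zero in $G_w$. So Theorem \ref{moore}(1) applies to the pairing on each $G_w$.
\end{proof}

We turn to higher dimension. Let $r\geq1$. For a field $F$ let $\Z/r(i)=\mu_r^{\otimes i}$ if $r$ is invertible in $F$, and $\Z/r(i)=\mu_{r'}^{\otimes i}\oplus W_s\Omega^i_{\log}[-i]$ if $\mathrm{ch}(F)=p$ and $r=p^sr'$ with $p\nmid r'$. We use the same notation for a symbol in $K^M_i(F)$ and for its class in $H^i(F,\Z/r(i))$. In \cite[Sec. 1]{Ka86b} Kato constructs a complex
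\begin{equation}\label{kato}
H^{d+1}(K,\Z/r(d))\xrightarrow{\delta}\bigoplus_{x\in X_{d-1}}H^{d}(k(x),\Z/r(d-1))\xrightarrow{\delta}\cdots\xrightarrow{\delta}\bigoplus_{x\in X_0}H^1(k(x),\Z/r).
\end{equation}
It is compatible with \'etale pullback and with the reduction from $r$ to a divisor of $r$. The component $\delta_{yx}$ is the sum over $v\in\Sigma(y,x)$ of a residue map $\delta_v$ followed by corestriction. We need the following properties.
\begin{itemize}
\item[(K1)] If $r$ is invertible in $k(v)$, then $\delta_v$ is the usual residue map of Galois cohomology.
\item[(K2)] If $\chi\in H^1(k(y),\Z/r)$ is unramified at $v$, the $u_j$ are units and $\varpi$ is a uniformizer at $v$, then
$$\delta_v(\chi\cup\{u_1,\dots,u_{i-1},\varpi\})=\pm\bar\chi\cup\{\bar u_1,\dots,\bar u_{i-1}\},$$
with a sign depending only on $i$. Comparing $\varpi$ and $u_i\varpi$ we see that $\delta_v(\chi\cup\{u_1,\dots,u_i\})=0$.
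\item[(K3)] For $x\in X_0$, evaluation at the Frobenius identifies $H^1(k(x),\Z/r)$ with $\Z/r$. For $y\succ x$ the map $\delta_{yx}:\mathrm{Br}(k(y))[r]\to\Z/r$ is then, up to a universal sign, the sum of the local invariants at the places in $\Sigma(y,x)$.
\end{itemize}

\begin{definition}\label{defsymbol}
Let $r\mid m$ and let $P$ be a maximal chain. We define $(-)_{P,r}$ as the composite
$$K^M_{d+1}(K)\to H^{d+1}(K,\mu_r^{\otimes(d+1)})=\mu_r\otimes H^{d+1}(K,\Z/r(d))\to\mu_r\otimes\Z/r=\mu_r,$$
where the second arrow is induced by $\delta_{p_1p_0}\circ\dots\circ\delta_{p_dp_{d-1}}$. We put $(-)_P:=(-)_{P,m}$, so that $(\alpha)_{P,r}=(\alpha)_P^{m/r}$.
\end{definition}

\begin{lemma}\label{recip}
If $X$ is proper and $K$ is not formally real, then the family $((-)_P)_P$ satisfies {\rm (R)}.
\end{lemma}

\begin{proof}
For $i\geq1$ this holds because (\ref{kato}) is a complex. Let $i=0$. Let $\gamma\in H^{d+1}(K,\Z/m(d))$ and let $\beta\in\mathrm{Br}(k(p_1))[m]$ be its iterated boundary along $P$. As $X$ is proper, every finite place of $k(p_1)$ has a centre on $X$. By (K3) and the reciprocity law for the Brauer group it remains to show that $\beta$ vanishes at the real places of $k(p_1)$.

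If there is such a place, then $k(p_1),\dots,k(p_d)$ have characteristic zero. The field $K(\sqrt{-1})$ has cohomological dimension at most $d+1$. So does $K$ by \cite{Se65b}, since its absolute Galois group is torsion free. Let $u\in H^2(\Q,\Z)$ be the class of the character of $\Q(\sqrt{-1})/\Q$. Then $u\cup\gamma=0$. By (K1) and the projection formula, $u\cup\beta=0$. This proves the claim, since cup product with $u$ is the periodicity isomorphism $H^2(\R,\mu_m)\to H^4(\R,\mu_m)$.
\end{proof}

\begin{lemma}\label{flag}
Let $Y\subset X$ be an integral closed subscheme of dimension $e$ and let $x$ be a closed point at which $Y$ is regular, with regular parameters $t_1,\dots,t_e$. Let $\chi\in H^1_{\text{\rm \'et}}(\cO_{Y,x},\Z/r)$. Then the iterated boundary of $\chi\cup\{t_1,\dots,t_e\}$ along the chain of primes $(0)\subset(t_1)\subset\dots\subset(t_1,\dots,t_e)$ is $\pm\chi(\mathrm{Frob}_x)$.
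\end{lemma}

\begin{proof}
The rings $\cO_{Y,x}/(t_1,\dots,t_j)$ are regular, so each step involves a single valuation and no corestriction. Now apply (K2) $e$ times.
\end{proof}

The following standard fact from Kummer theory accounts for the shape of formula (\ref{bms}).

\begin{lemma}\label{kummer}
Let $(R,\fm)$ be a henselian discrete valuation ring of mixed characteristic $(0,p)$ whose fraction field $F$ contains $\mu_{p^s}$, where $s\geq1$. Put $\lambda=\zeta_p-1$. Then $1+p^s\lambda R$ is the set of elements
$$a=(1+\lambda^pb)^{p^{s-1}},\qquad b\in R.$$
The Kummer character of $a$ in $H^1(F,\mu_{p^s})$ is unramified, and its reduction cuts out the splitting field of $T^p-T-\bar b$.
\end{lemma}

\begin{proof}
We have $p/\lambda^{p-1}\equiv-1$ mod $\fm$, so $\lambda^pR=p\lambda R$. For $j\geq1$ the polynomial $((1+p^j\lambda T)^p-1)/p^{j+1}\lambda$ lies in $R[T]$ and is congruent to $T$ modulo $\fm$. By Hensel's lemma the $p$-th power map therefore sends $1+p^j\lambda R$ onto $1+p^{j+1}\lambda R$. This gives the first claim.

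The Kummer character of $a$ is the image of that of $1+\lambda^pb$ under $H^1(F,\mu_p)\to H^1(F,\mu_{p^s})$. The second claim follows since $((1+\lambda T)^p-1)/\lambda^p-b$ is monic with reduction $T^p-T-\bar b$.
\end{proof}

\section{Main theorem}

We now prove Theorem \ref{main}. Part (1) follows from Proposition \ref{gen}, because the Milnor K-groups of a finite field vanish in degrees at least two. From now on $n=d+1$. The next proposition is part (2).

\begin{proposition}\label{upper}
The group $H:=SK_1(X,I)$ is cyclic of order dividing $m$. It vanishes if $X$ is not proper or if $K$ is formally real.
\end{proposition}

\begin{proof}
\emph{Step 1.} We choose a good open subset $U$ in which any two closed points are joined by a chain of curves. On an irreducible variety over a finite field any two distinct closed points lie on an irreducible curve, by \cite[Sec. 6, Lemma]{Mu70} applied to a geometric irreducible component. So if $\mathrm{ch}(K)>0$, every good $U$ will do. If $\mathrm{ch}(K)=0$, let $k$ be the algebraic closure of $\Q$ in $K$. A good $U$ is normal and hence maps to $\Spec\cO_k$, with geometrically irreducible generic fibre. Fix a closed point of this fibre. After deleting finitely many closed fibres, all remaining ones are irreducible and meet the closure of this point. Then $U$ is as required.

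For a closed point $x\in U$ let $H_x$ be the image of $C_x=k(x)^\times$ in $H$.

\emph{Step 2.} Let $y\in U\cap X_1$ and $L=k(y)$. Then $L$ is a global field and $C_y=K^M_2(L)$. Let $x$ be any closed point of $\cl y$, not necessarily in $U$. By Lemmas \ref{cont} and \ref{semilocal} there are homomorphisms $\psi_w:\mu(L_w)\to H$ for $w\in\Sigma(y,x)$ such that
\begin{equation}\label{psi}
[\partial_{yx}\alpha]=\sum_{w\in\Sigma(y,x)}\psi_w((\alpha)_w)\quad\text{in }H\text{ for all }\alpha\in K^M_2(L).
\end{equation}
Put $\psi_w=0$ if $w$ is a real place or a finite place without centre on $X$. By (\ref{global}), the map $\sum_w\psi_w$ on $\bigoplus_w\mu(L_w)$ kills the image of $K^M_2(L)$. By Theorem \ref{moore}(2) it factors through $\mu(L)$. Each single $\mu(L_w)$ surjects onto $\mu(L)$, so all the maps $\psi_w$ have the same image. We call this image $H_y$. In particular
\begin{equation}\label{zero}
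H_y=0\quad\text{if $L$ has a real place or a finite place without centre on $X$.}
\end{equation}

\emph{Step 3.} Suppose that the closed point $x\in\cl y$ lies in $U$. By weak approximation, the Hilbert symbols at the places in $\Sigma(y,x)$ are jointly surjective, and so are the tame symbols. Norms of finite fields are surjective, so Theorem \ref{purity} shows that $\partial_{yx}:K^M_2(L)\to k(x)^\times$ is onto. Hence (\ref{psi}) gives $H_x=H_y$.

By Step 1 the group $H_x$ is therefore independent of the closed point $x\in U$. By Proposition \ref{gen} it is all of $H$. Since every $y\in U\cap X_1$ specializes to a closed point of $U$, we obtain
\begin{equation}\label{equal}
H=H_x=H_y\quad\text{for all }x\in U\cap X_0\text{ and }y\in U\cap X_1.
\end{equation}

\emph{Step 4.} By (\ref{equal}), $H$ is cyclic and its order $h$ divides $|k(x)|-1$ for every closed point $x\in U$. Thus $h$ is invertible on $U$ and the \'etale covering $\mu_h\to U$ splits over every closed point. By the Chebotarev density theorem \cite{Se65a} this covering is trivial. Hence $h\mid m$.

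If $K$ is formally real, then by the Artin--Lang theorem $U_\Q$ has a closed point $y$ whose residue field has a real place. If $X$ is not proper, choose an integral compactification $\bar X$ and a closed point $x\in\bar X\setminus X$. The punctured spectrum of $\cO_{\bar X,x}$ is Jacobson, so one of its closed points $y$ lies in $U$. A place of $k(y)$ with centre $x$ has no centre on $X$. In both cases $H=0$ by (\ref{zero}) and (\ref{equal}).
\end{proof}

For the rest of this section $X$ is proper and $K$ is not formally real.

\begin{proof}[Proof of Theorem \ref{main}(3)]
By Lemmas \ref{dual} and \ref{recip} there is a unique homomorphism
$$h_I:SK_1(X,I)\to\mu(K)/\mu(X,I)$$
which sends $\partial_P\alpha$ to the class of $(\alpha)_P$ for all $P$ and $\alpha$. It is surjective. Indeed, let $x$ be a regular closed point of $X$ with residue characteristic prime to $m$ and let $t_1,\dots,t_d$ be regular parameters at $x$. Let $u\in\cO_{X,x}^\times$ lift a generator of $k(x)^\times$. The Kummer character of $u$ is unramified at $x$ and sends $\mathrm{Frob}_x$ to a generator of $\mu_m$. By Lemma \ref{flag} the symbol of $\{u,t_1,\dots,t_d\}$ along the chain defined by the $t_i$ generates $\mu(K)$.

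Suppose that $I\subset m^2\cO_X$. Let $x\in X_{d-1}$ and $v\in\Sigma(\eta,x)$. The image of $\cK_{d+1}(I)_x$ in $K^M_{d+1}(K)$ is generated by symbols of units $\{a,u_1,\dots,u_d\}$ with $a\in1+I_x$. The Kummer character of $a$ in $H^1(K,\mu_m)$ is unramified at $v$. For the part prime to the residue characteristic of $v$ this holds because $a$ is a unit. If the residue characteristic $p$ divides $m$, then $m^2$ is divisible by $p^{\ord_p(m)}(\zeta_p-1)$ and Lemma \ref{kummer} applies to the $p$-part. By (K2) the residue at $v$ of the symbol is zero. Hence $\mu(X,I)$ is trivial. So $h_I$ maps onto $\mu(K)$, and it is an isomorphism by Proposition \ref{upper}.

For general $I$ put $J=m^2I\neq0$. The composite
$$\mu(K)\xrightarrow{h_J^{-1}}SK_1(X,J)\to SK_1(X,I)$$
sends $(\alpha)_P$ to $\partial_P\alpha$. It is therefore surjective, and it kills $\mu(X,I)$ by (\ref{local}). The induced map is inverse to $h_I$.
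\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
As $X$ is normal, $\mu(K)\subset\cO(X)^\times$. Let $q=p^s>1$ be a prime power dividing $m$ and put $\lambda=\zeta_p-1$. By (3), $q$ divides the order of $SK_1(X,I)$ if and only if $\mu(X,I)\subset\mu(K)^q$. This is equivalent to the condition
\begin{equation}\label{criterion}
(\alpha)_{P,q}=1\quad\text{for all $P$ and all $\alpha$ in the image of }\cK_{d+1}(I)_{p_{d-1}}.
\end{equation}
We have to show that (\ref{criterion}) holds if and only if $I\subset q\lambda\cO_X$. We identify points of codimension one with their valuations.

Assume that $I\subset q\lambda\cO_X$. Let $v\in X_{d-1}$ and let $a\in1+I_v$ be a unit. Its Kummer character in $H^1(K,\mu_q)$ is unramified at $v$. This is clear if $p$ is invertible in $k(v)$, and otherwise it follows from Lemma \ref{kummer}. So (K2) gives (\ref{criterion}).

Assume that $I\not\subset q\lambda\cO_X$. By normality there is a point $v\in X_{d-1}$ with $v(I)<v(q\lambda)$. Then $k(v)$ has characteristic $p$ and $K$ has characteristic zero. Let $x$ be a regular closed point of $Y=\cl v$ with regular parameters $\bar t_1,\dots,\bar t_{d-1}$. Choose $\bar b\in\cO_{Y,x}$ such that $T^p-T-\bar b$ has no root in $k(x)$. Lift these elements to $t_1,\dots,t_{d-1},b\in\cO_{X,v}^\times$ and let $\varpi$ be a uniformizer at $v$. Put
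$$a=(1+\lambda^pb)^{p^{s-1}}\quad\text{and}\quad\alpha=\{a,\varpi,t_1,\dots,t_{d-1}\}.$$
By Lemma \ref{kummer} the Kummer character of $a$ in $H^1(K,\mu_q)$ is unramified at $v$. Its reduction extends to $\cO_{Y,x}$ and is non-trivial on $\mathrm{Frob}_x$. Let $P$ be the maximal chain with $p_{d-1}=v$ defined by the $\bar t_i$. Then (K2) and Lemma \ref{flag} show that $(\alpha)_{P,q}\neq1$.

On the other hand write $a=1-e\varpi$. Then $e\neq0$ and $v(e)\geq v(q\lambda)-1$. Since $v(q\lambda)\geq2$ and $v(q\lambda)>v(I)$, we have $e\in I_v\cap\fm_v$. By (\ref{ds}),
$$\alpha=\Big\{\frac{1-e\varpi}{1-e},\ \frac{\varpi-1}{1-e},\ t_1,\dots,t_{d-1}\Big\}.$$
All entries on the right are units and the first lies in $1+I_v$. So $\alpha$ lies in the image of $\cK_{d+1}(I)_v$, and (\ref{criterion}) fails.
\end{proof}

\begin{example}
In dimension at least two, $SK_1(X,I)$ can be non-zero although the field of constants is real. Let $X\subset\mathbb P^2_\Z$ be the conic $x^2+y^2+z^2=0$. It is smooth over $\Z[1/2]$. Writing the equation as $(x+y+z)^2=2(xy+yz+zx)$, we see that $X$ is also regular at the generic point of the fibre over $2$. Being a hypersurface, $X$ is thus normal. Its function field is not formally real and $m=2$. Hence $SK_1(X,I)\cong\Z/2$ if $I\subset4\cO_X$, and $SK_1(X,I)=0$ otherwise.
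\end{example}

\section{Relation with reciprocity laws and the Nisnevich topology}\label{secrel}

We first deduce the uniqueness of reciprocity laws.

\begin{proof}[Proof of Corollary \ref{unique}]
By Lemma \ref{dual} there is a homomorphism $\phi':SK_1(X,I)\to A$ with $c_P=\phi'\circ\partial_P$ for all $P$. If $K$ is formally real, its source is zero by Theorem \ref{main}(2). Otherwise we take for $\phi$ the composite of $\mu(K)\to\mu(K)/\mu(X,I)$ with $\phi'\circ h_I^{-1}$. It is unique because some $(-)_P$ is surjective, as we saw in the proof of Theorem \ref{main}(3).
\end{proof}

Kato and Saito form their class groups in the Nisnevich topology. In the weights considered here this makes no difference for normal schemes.

\begin{corollary}
Let $X$ be normal and $n>d$. Then the map
$$H^d(X,\cK_n(I))\to H^d_\Nis(X,\cK_n(I))$$
is an isomorphism.
\end{corollary}

\begin{proof}
By \cite[Thm. 2.5]{KS86} the target is generated by the groups $K^M_{n-d}(k(x))$ for the closed points $x$ of a good open subset. So the map is surjective. By Theorem \ref{main} we may now assume that $n=d+1$, that $X$ is proper and that $K$ is not formally real. It suffices to show that the target surjects onto $\mu_r$, with $r$ as in Theorem \ref{main}(4).

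If $\mathrm{ch}(K)>0$, put $X'=X$. Otherwise use resolution of singularities over $\Q$ to find a proper birational morphism $X'\to X$ with $X'$ normal and $X'_\Q$ smooth. A real point of $X'$ would give an ordering of $K$, so $X'(\R)=\emptyset$. By (K3) and the reciprocity law for the Brauer group, summation over the closed points therefore defines a map from the last cohomology group of the complex (\ref{kato}) for $X'$ to $\Z/r$.

The complexes (\ref{kato}) for the \'etale $X'$-schemes form a complex $\mathcal C$ of Nisnevich sheaves in degrees $0,\dots,d$. Its terms are direct sums of direct images from points and are thus acyclic. The ideal $I'=I\cO_{X'}$ is contained in $p^{\ord_p(r)}(\zeta_p-1)\cO_{X'}$ for all $p\mid r$. By Lemma \ref{kummer} and (K2), the Galois symbol therefore defines a morphism of complexes $\cK_{d+1}(I')\to\mu_r\otimes\mathcal C$. We obtain a map
$$H^d_\Nis(X,\cK_{d+1}(I))\to H^d_\Nis(X',\cK_{d+1}(I'))\to\mu_r\otimes H^d_\Nis(X',\mathcal C)\to\mu_r.$$
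Let $P$ be a maximal chain in an open subset over which $X'\to X$ is an isomorphism. By the functoriality of the coniveau spectral sequence, our map sends the class of $\partial_P\alpha$ to $(\alpha)_{P,r}^{\pm1}$. It is therefore surjective by Lemma \ref{flag}, as in the proof of Theorem \ref{main}(3).
\end{proof}

\end{document}
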